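# Hypothesis Testing at High Confidence: A Square-Root Law for Arbitrary Null Hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a goodness-of-fit problem can be solved with constant error probability from $n$ observations. We ask how many observations are needed for error probability $\beta$. The standard answer, a majority vote over disjoint blocks, is $n\log(1/\beta)$. We show that, after a constant-factor change in the separation $\epsilon$, of order
$$n\sqrt{\log(1/\beta)}+\log(1/\beta)/\epsilon^2$$
observations suffice. This holds on any sample space, for every simple null, for every null that specifies a conditional distribution, and in every norm dominated by total variation. Neither term can be improved in general. For a completely arbitrary composite null on $d$ categories the same law holds with $\log(1/\beta)$ multiplied by $\sqrt{\log d}$, and this power of $\log d$ is the best possible. Our tests use the original test as a black box. They rest on a deviation inequality for U-statistics of any order, whose exponent is the square of Hoeffding's. As consequences we obtain high-probability estimators of arbitrary functionals, private tests of arbitrary hypotheses, and adaptive tests of Lipschitz densities.

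## 1 Introduction

The minimax theory of goodness-of-fit studies how many independent observations from $P$ are needed to distinguish
$$H_0: P\in\mathcal C\qquad\text{versus}\qquad H_1:P\in\mathcal A, \tag{1}$$
where $\mathcal A$ typically consists of the distributions at distance at least $\epsilon$ from $\mathcal C$. Sharp answers are known in many cases. For multinomials [28] and Lipschitz densities [5] they are known for each individual null distribution. Most of this theory treats the error probabilities as constants.

Much smaller error probabilities are needed whenever one reports a small p-value, corrects for multiplicity, or combines tests to adapt to an unknown parameter. Balakrishnan and Wasserman [5, Appendix F] met this difficulty in adapting to an unknown Lipschitz constant. They lost a logarithmic factor in the sample size, traced the loss to the error bounds available for the underlying multinomial test, and asked whether it is necessary.

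The general remedy is to run a test that needs $n$ observations on about $\log(1/\beta)$ disjoint blocks and to take a majority vote. In some problems this is known to be wasteful. Testing uniformity on $d$ categories takes $(\sqrt{d\log(1/\beta)}+\log(1/\beta))/\epsilon^2$ observations, up to constants [11, 15]. Gains are also known for discrete two-sample and independence testing [10] and for several smoothness classes [13, 17]. Each of these results comes from analyzing a statistic designed for the problem. To our knowledge, no improvement on the majority vote has been available for general hypotheses.

We show that the square-root dependence is a general feature of goodness-of-fit testing. We treat two settings.

1. **Simple and conditionally specified nulls.** The sample space is arbitrary. The null specifies either the whole distribution or a conditional distribution, as in two-sample testing.
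2. **Arbitrary nulls for multinomials.** The null is any set of distributions on $d$ categories. We assume no convexity, symmetry or smoothness.

The first idea is to let the blocks overlap. A vote over all blocks of size $n$, in a sample of size $N$, errs with probability $e^{-cN^2/n^2}$ rather than $e^{-cN/n}$, provided the test is also correct in a small neighborhood of $P$. Under the alternative this proviso costs only a constant factor in $\epsilon$. Under the null it can be very costly, since a test need not accept anything outside $\mathcal C$. The second idea removes the proviso under the null. We show that even an exponentially unlikely sample from the null can be turned into a typical one by thinning it and inserting a few points.

Section 2 fixes notation and summarizes the results. Section 3 proves the inequality for overlapping blocks and applies it to estimation. Sections 4 and 5 treat the two settings above, and Section 6 lists open questions. The Appendix contains two technical lemmas, the lower bound, and the proofs concerning adaptation and privacy.

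## 2 Background and Problem Setup

### 2.1 Sample complexity and error probabilities

We observe i.i.d. $X_1,X_2,\ldots$ from a distribution $P$ on a measurable space $\mathcal X$. A test is a measurable map $\phi:\mathcal X^n\to[0,1]$, giving the probability of rejection. It has *error* $\beta$ for (1) if $\mathbb E_P\phi\le\beta$ for all $P\in\mathcal C$ and $\mathbb E_P(1-\phi)\le\beta$ for all $P\in\mathcal A$. The smallest $n$ for which such a test exists is denoted by $n_\beta(\mathcal C,\mathcal A)$. Throughout,
$$\lambda=\log(1/\beta)\ge3,$$
and the reference error level is $0.1$. By Hoeffding's inequality the majority vote gives
$$n_\beta(\mathcal C,\mathcal A)\le4\lambda\,n_{0.1}(\mathcal C,\mathcal A). \tag{2}$$

We write $\mathrm{TV}(P,Q)=\sup_A|P(A)-Q(A)|$ and $\mathrm{KL}(Q,P)=\int\log(dQ/dP)\,dQ$. For $0<\delta\le1$, the set $\mathcal A^\delta$ consists of the distributions within total variation distance $\delta$ of a member of $\mathcal A$. The symbols $c,C$ denote positive constants, universal unless stated otherwise.

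We use three standard facts. Pinsker's inequality states that $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$. The Bretagnolle–Huber inequality states that the two errors of any test between $P$ and $Q$ sum to at least $\frac12e^{-\mathrm{KL}(Q,P)}$. Finally, by data processing, for any event $G$,
$$Q(G)\ge\tfrac12\ \text{ and }\ P(G)\le\tau\quad\Longrightarrow\quad \mathrm{KL}(Q,P)\ge\tfrac12\log(1/\tau)-\log2. \tag{3}$$

### 2.2 Overview of the results

Our basic tool concerns statistics computed on overlapping blocks.

- Theorem 1 is a deviation inequality for bounded U-statistics, with constants free of the order and of the sample space.
- Theorem 2 uses it to bound the minimax quantiles for estimating any functional.

Our main results concern testing.

- Theorem 3 establishes the square-root law for simple and conditionally specified nulls. Corollary 2 uses it to reduce the price of adaptation in [5] from a logarithm to the square root of an iterated logarithm.
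- Theorem 4 establishes the law for every null hypothesis on $d$ categories, with $\lambda\sqrt{\log d}$ in place of $\lambda$.
- Theorem 5 gives a null for which the majority vote is optimal as long as $\lambda\le\sqrt{\log d}$.

## 3 Subsampling with Overlapping Blocks

For a measurable kernel $h:\mathcal X^n\to[0,1]$ and a sequence $x=(x_1,\ldots,x_N)$, let $U_h(x)$ be the average of $h(x_{i_1},\ldots,x_{i_n})$ over all ordered $n$-tuples of distinct indices. We write $\mathbb E_Qh=\int h\,dQ^n$.

**Theorem 1.** *Let $N\ge4n$ and $X\sim P^N$. With probability at least $1-e^{-\lambda}$,*
$$U_h(X)\le\sup\Big\{\mathbb E_Qh:\ \mathrm{KL}(Q,P)\le\frac{3\lambda}N\Big\}+\frac{n\sqrt{2\lambda}}N+e^{-\lambda}. \tag{4}$$

**Remarks:**

- Hoeffding's inequality [14] bounds $U_h-\mathbb E_Ph$ by $\sqrt{\lambda/(2\lfloor N/n\rfloor)}$, which is vacuous once $\lambda\ge2N/n$. The remainder in (4) stays small until $\lambda$ is of order $(N/n)^2$.
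- Up to the constant 3, the supremum is the value predicted by the large deviation principle for U-statistics of fixed order [12]. The known finite-sample refinements of Hoeffding's bound [3, 4, 21] proceed through the Hoeffding decomposition, which we do not use.
- The proof combines two known devices. Conditioning on the rare event goes back to Csiszár [9]. Revealing a random number of coordinates to decorrelate the rest is the pinning argument of [22, 26]. It has been used for finite de Finetti theorems [6] and, together with subsampling, for adversarial corruption [7]. We run it with the divergence from $P$ in place of the entropy. The budget per coordinate is then $\lambda/N$ rather than $\log|\mathcal X|$, and this produces the square.

We mostly use Theorem 1 in the following form.

**Lemma 1.** *Let $q\ge3$, and suppose that $\mathbb E_Qh\le0.1$ whenever $\mathrm{TV}(Q,P)\le\delta$. If $N\ge5n\sqrt q$ and $N\ge3q/(2\delta^2)$, then $P^N(U_h\ge1/2)\le e^{-q}$.*

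*Proof.* Apply Theorem 1 with $\lambda=q$. By Pinsker's inequality the right side of (4) is at most $0.1+\sqrt2/5+e^{-3}<0.44$. ∎

### 3.1 Estimating a functional

Let $F$ map the distributions on $\mathcal X$ into a space with metric $\rho$. The minimax quantile [19], denoted by $M_N(\beta)$, is the infimum of those $r$ for which some estimator satisfies $P^N(\rho(\widehat F,F(P))>r)\le\beta$ for all $P$. Define the modulus
$$\omega(\eta)=\sup\{\rho(F(P),F(Q)):\ \mathrm{KL}(Q,P)\le\eta\}.$$

**Theorem 2.** *For every functional $F$ and all $N\ge5n\sqrt\lambda$,*
$$\tfrac12\,\omega\Big(\frac\lambda{3N}\Big)\ \le\ M_N(\beta)\ \le\ 3M_n(0.1)+3\,\omega\Big(\frac{3\lambda}N\Big).$$

*Proof.* Let $\widehat F$ use $n$ observations and have accuracy $r$ with probability $0.9$. Put $R=r+\omega(3\lambda/N)$ and $h=\mathbb I\{\rho(\widehat F,F(P))>R\}$. The supremum in (4) is at most $0.1$. Hence, with probability at least $1-\beta$, more than half of the estimates computed from the $n$-tuples lie within $R$ of $F(P)$.

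As in [24], select the estimate that is the center of the smallest ball containing more than half of the estimates. This ball has radius at most $2R$ and contains an estimate within $R$ of $F(P)$. The error is therefore at most $3R$.

For the lower bound, if $\mathrm{KL}(Q,P)\le\lambda/(3N)$, then the errors of any test between $P^N$ and $Q^N$ sum to at least $\frac12e^{-\lambda/3}>2\beta$. ∎

**Remarks:**

- The estimator needs no knowledge of $r$ or $\omega$. Its guarantee is local, since the proof involves only distributions near $P$.
- Because $U_h<0.44$, it is enough to use $O(\lambda)$ randomly chosen blocks, at the cost of doubling $\beta$. The computation is then of the same order as for disjoint blocks.

### 3.2 Proof of Theorem 1

Let $a$ be the supremum in (4), and let $E$ be the event that (4) fails. Suppose that $P^N(E)>e^{-\lambda}$. The law $\mu=P^N(\cdot\mid E)$ is exchangeable, and $\mathrm{KL}(\mu,P^N)=\log(1/P^N(E))<\lambda$. Below, $\mathbb E$ without a subscript refers to $\mu$.

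**Decorrelation.** Let $Q_t$ be the conditional law of $X_{t+1}$ given $X_1,\ldots,X_t$, and put $\kappa_t=\mathbb E\,\mathrm{KL}(Q_t,P)$. The chain rule gives $\sum_{t=0}^{N-1}\kappa_t<\lambda$. By exchangeability, $\kappa_t=\mathbb E\log\frac{dQ_t}{dP}(X_{t+j+1})$ for $0\le j<N-t$. Consequently
$$\kappa_{t+j}-\kappa_t=\mathbb E\,\mathrm{KL}(Q_{t+j},Q_t)\ge0.$$
Thus $\kappa_t$ is nondecreasing, and $\kappa_t\le2\lambda/N$ for $t\le N/2$.

Let $\mu_t$ be the conditional law of $(X_{t+1},\ldots,X_{t+n})$ given $X_1,\ldots,X_t$. By the chain rule,
$$\mathbb E\,\mathrm{KL}(\mu_t,Q_t^n)=\sum_{j=0}^{n-1}(\kappa_{t+j}-\kappa_t).$$
Put $T=\lceil N/4\rceil$. For each $j<n$ the sum $\sum_{t<T}(\kappa_{t+j}-\kappa_t)$ telescopes, and it is at most $j\kappa_{T+j-1}\le2j\lambda/N$. Therefore
$$\frac1T\sum_{t<T}\mathbb E\,\mathrm{KL}(\mu_t,Q_t^n)\le\frac{4n^2\lambda}{N^2}.$$
By exchangeability, $\mathbb EU_h=\mathbb E\int h\,d\mu_t$ for every $t<T$. Pinsker's and Jensen's inequalities now give
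$$\mathbb EU_h\le\frac1T\sum_{t<T}\mathbb E\big[\mathbb E_{Q_t}h\big]+\frac{n\sqrt{2\lambda}}N. \tag{5}$$

**Locating $Q_t$.** Let $\pi_t=P^N(E\mid X_1,\ldots,X_t)$. Given the first $t$ coordinates, the law of the others under $\mu$ has divergence $\log(1/\pi_t)$ from $P^{N-t}$, and each of its marginals is $Q_t$. Divergence from a product measure is superadditive, so
$$(N-t)\,\mathrm{KL}(Q_t,P)\le\log(1/\pi_t).$$
Moreover $\mu(\pi_t<e^{-2\lambda})\le e^{-2\lambda}/P^N(E)\le e^{-\lambda}$. For $t<T$ we have $N-t>3N/4$, so $\mathrm{KL}(Q_t,P)\le3\lambda/N$ with $\mu$-probability at least $1-e^{-\lambda}$.

It follows that $\mathbb E[\mathbb E_{Q_t}h]\le a+e^{-\lambda}$. By (5), $\mathbb EU_h$ is at most the right side of (4). But $U_h$ exceeds that value everywhere on $E$, which is a contradiction. ∎

## 4 Testing Simple and Conditionally Specified Nulls

Write each observation as $X=(Z,Y)$ and fix a Markov kernel $K$. In this section $\mathcal C$ consists of all distributions under which $Y$ given $Z$ has law $K(Z,\cdot)$. The law of $Z$ is unrestricted.

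Taking $Z$ constant gives a simple null. Taking $Y$ to be a group label and $K$ a fair coin gives the two-sample problem. Tests of symmetry about zero, and tests of a specified regression model with unknown design, have the same form.

For any $P$, let $P^0$ be the member of $\mathcal C$ with the same $Z$-marginal. For any set $\mathcal A$ of alternatives, let
$$\mathcal A_{1/2}=\{(P+P^0)/2:\ P\in\mathcal A\}.$$

**Theorem 3.** *Let $n=n_{0.1}(\mathcal C,\mathcal A_{1/2}^\delta)$. There is a test of $\mathcal C$ against $\mathcal A$ with error $\beta$ whenever the sample size satisfies*
$$N\ge32\max\{n\sqrt\lambda,\ \lambda/\delta^2\}.$$

For alternatives defined by a distance, passing to $\mathcal A_{1/2}^\delta$ only changes a constant. Let $\|\cdot\|$ be any seminorm on signed measures with $\|P-Q\|\le\mathrm{TV}(P,Q)$. Let $n_\beta(\epsilon)$ be the sample complexity of testing $\mathcal C$ against $\{P:\|P-P^0\|\ge\epsilon\}$.

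**Corollary 1.** *For every kernel $K$, every such seminorm and every $0<\epsilon\le1$,*
$$n_\beta(\epsilon)\le C\Big(n_{0.1}(\epsilon/4)\sqrt{\log(1/\beta)}+\frac{\log(1/\beta)}{\epsilon^2}\Big). \tag{6}$$

*Proof.* Take $\delta=\epsilon/8$. If $Q$ is within $\delta$ of $(P+P^0)/2$, then $Q^0$ is within $\delta$ of $P^0$. Hence $\|Q-Q^0\|\ge\epsilon/2-2\delta=\epsilon/4$. ∎

**Remarks:**

- The result is local: the same null appears on both sides of (6), and $C$ does not depend on it.
- The admissible seminorms include total variation, binned total variation and, after scaling, every integral probability metric over a bounded class of functions. Examples are the 1-Wasserstein distance on a bounded space and maximum mean discrepancies with bounded kernels.

### 4.1 Examples

**Example 1 (Uniform null).** On $d$ categories, $n_{0.1}(\epsilon)\le C\sqrt d/\epsilon^2$ in total variation [25, 28]. Then (6) gives $n_\beta(\epsilon)\le C(\sqrt{d\lambda}+\lambda)/\epsilon^2$. This recovers the upper bound of [11]. The matching lower bound in [11] shows that neither term of (6) can be improved.

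**Example 2 (Lipschitz densities).** Let $p_0$ be an $L_0$-Lipschitz density on $\mathbb R^k$. With $\gamma=2/(3+k)$, the truncated functional of [5] is
$$T_\sigma(p_0)=\inf_{B:\,P_0(B)\ge1-\sigma}\Big(\int_Bp_0^\gamma\Big)^{1/\gamma}.$$
Balakrishnan and Wasserman test $p_0$ against the $L$-Lipschitz densities at $\ell_1$ distance at least $\epsilon$ using a constant multiple of
$$m(L,\epsilon)=L^{k/2}\,T_{c\epsilon}(p_0)\,\epsilon^{-(4+k)/2}$$
observations, where $c$ is a small constant. When $L$ is unknown, their bound loses a factor $\log N$.

**Corollary 2.** *Fix $\alpha\le e^{-3}$. For each $N$ there is a single level-$\alpha$ test with the following property. For all $L\ge L_0$ and $0<\epsilon\le2$, its Type II error against $L$-Lipschitz densities with $\|p-p_0\|_1\ge\epsilon$ is at most $\alpha$, provided that*
$$N\ge C_{k,\alpha}\,m(L,\epsilon/8)\sqrt{\log\log(16L/L_0)}.$$

**Remark:** The condition forces $L/L_0\le C_{k,\alpha}N^{2/k}$, so the loss is at most of order $\sqrt{\log\log N}$ for every $p_0$. This is the classical price of adapting to smoothness in the Gaussian model and at the uniform null [16, 27]. The logarithmic loss in [5] is therefore unnecessary. The proof is in Appendix C.

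### 4.2 A coupling for unlikely samples

Let $\mathbf P=P_1\otimes\cdots\otimes P_N$. Given $X$, the *resampled sequence* $\widetilde X$ is obtained by replacing each $X_i$, independently with probability $1/2$, by a fresh draw from $P_i$. We use $\perp$ for an erasure symbol.

**Lemma 2.** *Let $E$ be an event with $\mathbf P(E)=e^{-I}>0$, and let $X\sim\mathbf P(\cdot\mid E)$. One can construct, jointly with $X$, sequences $B\in\{0,1\}^N$, $X'\in(\mathcal X\cup\{\perp\})^N$ and $X''\in\mathcal X^N$ with the following properties.*

1. *[Typical sample] The $X_i'$ are independent with laws $\frac12P_i+\frac12\delta_\perp$, and $X_i'=X_i$ whenever $B_i=1$.*
2. *[Few insertions] The count $J=\#\{i:B_i=0,\ X_i'\ne\perp\}$ has mean at most $I$.*
3. *[Nearly fair thinning] The law of $(X,B)$ has divergence at most $6I$ from the law under which $B$ is uniform and independent of $X$.*
4. *[Nearly fair resampling] $X''\sim\mathbf P$, and the law of $(X,X'')$ has divergence at most $7I$ from the law of $(X,\widetilde X)$.*

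The proof, in Appendix A, is a sequential coupling in the manner of Marton [20]. The consequence of part 4 that we use below is a form of reverse hypercontractivity [23], which was applied to testing in [18] to prove converse bounds. Resampling requires knowledge of the $P_i$. Parts 1–3 will let us dispense with that knowledge in Section 5.

### 4.3 Proof of Theorem 3

Let $\phi$ be a test of $\mathcal C$ against $\mathcal A_{1/2}^\delta$ with error $0.1$ and sample size $n$, and put $h=1-\phi$. Form $\widetilde X$ by redrawing each $Y_i$ from $K(Z_i,\cdot)$, independently with probability $1/2$. Define
$$A(X)=\Pr\big(U_h(\widetilde X)\ge1/2\mid X\big).$$
The test accepts $H_0$ if and only if $A(X)\ge e^{-20\lambda}$.

**Type II error.** Under $P\in\mathcal A$, the sequence $\widetilde X$ is i.i.d. from $(P+P^0)/2$. Lemma 1 applies with $q=21\lambda$ and gives $\mathbb EA(X)\le e^{-21\lambda}$. By Markov's inequality the test accepts with probability at most $e^{-\lambda}$.

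**Type I error.** Under the null, $V=\mathbb E[U_\phi(X)\mid Z_1,\ldots,Z_N]$ is a U-statistic of order $n$ in the $Z_i$. Its kernel has mean at most $0.1$ under every law for $Z$, because $\mathcal C$ leaves that law unrestricted. Theorem 1, with $\lambda+1$ in place of $\lambda$, shows that $V\le1/4$ with probability at least $1-e^{-\lambda-1}$.

Condition on values of the $Z_i$ for which $V\le1/4$. The conditional law $\mathbf P$ of $X$ is a product measure, and $\mathbf P(U_h\ge1/2)\ge1/2$ by Markov's inequality. Let $E$ be the rejection event. We may assume that $\mathbf P(E)=e^{-I}>0$.

In the coupling of Lemma 2 we have $\Pr(U_h(X'')\ge1/2)\ge1/2$. By the definition of $E$, we also have $\Pr(U_h(\widetilde X)\ge1/2)\le e^{-20\lambda}$. Part 4 and (3) give $7I\ge10\lambda-\log2$, so $I\ge\lambda+1$. The Type I error is thus at most $2e^{-\lambda-1}\le e^{-\lambda}$. ∎

## 5 Testing Arbitrary Hypotheses About Multinomials

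We now take $\mathcal X=\{1,\ldots,d\}$ with $d\ge2$, and place no restriction on $\mathcal C$ or $\mathcal A$.

**Theorem 4.** *Let $n=n_{0.1}(\mathcal C,\mathcal A^\delta)$. Then*
$$n_\beta(\mathcal C,\mathcal A)\le C\left(n\sqrt\lambda\,(\log d)^{1/4}+\Big(\frac{n^2\lambda^2\log d}{\delta^2}\Big)^{1/3}+\frac\lambda{\delta^2}\right). \tag{7}$$

In this section $n_\beta(\epsilon)$ refers to testing $\mathcal C$ against all distributions at total variation distance at least $\epsilon$ from $\mathcal C$. Take $\delta=\epsilon/2$, and bound the middle term of (7) using $x^{2/3}y^{1/3}\le x+y$. For every null hypothesis this gives
$$n_\beta(\epsilon)\le C\Big(n_{0.1}(\epsilon/2)\sqrt{\lambda_d}+\frac{\lambda_d}{\epsilon^2}\Big),\qquad\lambda_d=\log(1/\beta)\sqrt{\log d}. \tag{8}$$
The next result shows that the dependence on $d$ is real.

**Theorem 5.** *Let $n$ and $M\ge2n^2$ be powers of two, and let $d=M+M^2$. There is a null hypothesis on $d$ categories such that $n_{0.1}(\epsilon)\le Cn/\epsilon$ for all $1/n\le\epsilon\le1$, while for every $\lambda\ge3$,*
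$$n_\beta(1/2)\ge\frac n2\min\{\lambda,\sqrt{\log d}\}.$$

**Remarks:**

- The two theorems locate the point at which the majority vote stops being optimal in the worst case. Fix $\epsilon$, and suppose that $n\gg\sqrt{\log d}$. For $\lambda\le\sqrt{\log d}$ there is a null that requires of order $n\lambda$ observations. For $\lambda\gg\sqrt{\log d}$, every null can be tested with $o(n\lambda)$ observations.
- Taking $\lambda=\sqrt{\log d}$ shows that the exponent $1/4$ in (7) cannot be lowered.
- Theorem 5 is proved in Appendix B. Its null places a small mass on one category, which tells the statistician where to look. That category may be missing from the sample, and it must then be guessed.

### 5.1 Examples

**Example 3 (Shape constraints).** Fix a small $\epsilon$. Monotonicity, unimodality and log-concavity can each be tested with $O(\sqrt d)$ observations [1]. By (8), error $\beta$ is attainable with $O(\sqrt{d\lambda}\,(\log d)^{1/4})$ observations when $\lambda\le d/\sqrt{\log d}$.

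This is optimal up to the factor $(\log d)^{1/4}$. Indeed, the mixture of alternatives used in [1, 25] has divergence $O(N^2/d)$ from the uniform null, so the Bretagnolle–Huber inequality forces $N\ge c\sqrt{d\lambda}$. The bound (8) applies equally to conditional independence, log-linear models and latent class models, whether or not their optimal rates are known.

**Example 4 (Robustness and privacy).** A test is $\eta$-differentially private if changing one observation changes the probability of each decision by a factor of at most $e^\eta$.

**Corollary 3.** *Let $\mathcal C$ be any null on $d$ categories, let $m\ge1$ be an integer, and put $m_d=m\sqrt{\log d}$. With $C(n_{0.1}(\epsilon/2)\sqrt{m_d}+m_d/\epsilon^2)$ observations, error $0.1$ at separation $\epsilon$ is attained by*

1. *a test that remains valid when an adversary inspects the sample and replaces up to $m/2$ observations, and by*
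2. *a $(5/m)$-differentially private test.*

**Remark:** The usual general method for making a test $\eta$-private multiplies its sample size by $1/\eta$ [8]. In the leading term above the dependence is $1/\sqrt\eta$, which is necessary already for uniformity testing [2]. The proof is in Appendix D.

### 5.2 Proof of Theorem 4

Let $\phi$ be a test of $\mathcal C$ against $\mathcal A^\delta$ with error $0.1$ and sample size $n$. Let $N$ be an integer at least as large as the right side of (7). By (2) we may assume that $N<4n\lambda$.

**Parameters.** Put
$$m=\lceil8\lambda\rceil\le9\lambda,\qquad s=\Big\lceil\frac{90n^2m^2}{N^2}\Big\rceil,\qquad q=16\lambda+s\log d.$$
Since $N<4n\lambda$, we have $s\le7306\,n^2\lambda^2/N^2$. Hence
$$\frac{n^2q}{N^2}\le\frac{16n^2\lambda}{N^2}+\frac{7306\,n^4\lambda^2\log d}{N^4},\qquad
\frac q{\delta^2N}\le\frac{16\lambda}{\delta^2N}+\frac{7306\,n^2\lambda^2\log d}{\delta^2N^3}.$$
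If the constant in (7) is large enough, it follows that
$$N\ge20n\sqrt q\qquad\text{and}\qquad N\ge24q/\delta^2. \tag{9}$$
In particular $N\ge80n\sqrt\lambda$ and $N\ge384\lambda/\delta^2$.

**The test.** Take a list $w\in\mathcal X^s$ and a number $\theta\in[0,1]$. Let $h_{w,\theta}(x_1,\ldots,x_n)$ be the probability that $\phi$ accepts after each $x_i$ has been replaced, independently with probability $\theta$, by a uniformly chosen entry of $w$.

Call a sequence $y$ of length $N'$ *repairable* if $N'\ge N/4$ and
$$U_{h_{w,\theta}}(y)\ge\tfrac12\quad\text{for some }w\in\mathcal X^s\text{ and some }\theta\in\Big\{\frac j{N'+j}:\ j=0,\ldots,m\Big\}.$$
For $B\in\{0,1\}^N$, write $X_B$ for the subsequence $(X_i:B_i=1)$. Let $A(X)$ be the fraction of vectors $B$ for which $X_B$ is repairable. The test accepts $H_0$ if and only if $A(X)\ge e^{-13\lambda}$.

#### 5.2.1 Type II error

Let $P\in\mathcal A$, and fix $B$ with $N'\ge N/4$ ones. Then $X_B$ is an i.i.d. sample from $P$.

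Fix $w$ and an allowed $\theta$, and note that $\theta\le4m/N\le\delta/2$. Let $R_w$ be the empirical distribution of $w$. Then $\mathbb E_Qh_{w,\theta}$ is the probability that $\phi$ accepts a sample from $(1-\theta)Q+\theta R_w$. If $\mathrm{TV}(Q,P)\le\delta/2$, this mixture lies in $\mathcal A^\delta$, so the probability is at most $0.1$.

By (9), Lemma 1 applies with sample size $N'$ and radius $\delta/2$. A union bound over $w$ and $\theta$, followed by averaging over $B$, gives
$$\mathbb EA(X)\le(m+1)\,d^se^{-q}\le e^{-14\lambda}.$$
By Markov's inequality the test accepts with probability at most $e^{-\lambda}$.

#### 5.2.2 Type I error

Lemma 2 will repair an unlikely sample by inserting about $\lambda$ points. A single block sees only a few of these. The next lemma, proved in Appendix A, shows that a short list can therefore stand in for all of them.

**Lemma 3.** *Let $z$ be a sequence of length $M\ge2n$, and let $y$ be obtained by deleting $J\le M-n$ of its entries. With $\theta=J/M$, there is a list $w\in\mathcal X^s$ such that*
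$$1-U_{h_{w,\theta}}(y)\le U_\phi(z)+\frac{3n^2J}{2M^2}+\frac{n^2J^2}{2M^2s}.$$

Let $P\in\mathcal C$, and let $E$ be the rejection event. Suppose that $P^N(E)=e^{-I}$ with $I<\lambda$. Apply Lemma 2 with every $P_i$ equal to $P$. Let $z$ be the sequence of unerased entries of $X'$, and let $M$ be its length. Then $X_B$ is obtained from $z$ by deleting $J$ entries.

By part 1, $M$ is binomial with parameters $N$ and $1/2$, and given $M$ the sequence $z$ is i.i.d. from $P$. Hoeffding's inequality, Markov's inequality and part 2 give
$$\Pr(M<N/3)\le e^{-N/18}\le\tfrac18,\qquad\Pr\big(M\ge N/3,\ U_\phi(z)>0.4\big)\le\tfrac14,\qquad\Pr(J>m)\le\tfrac18.$$
With probability at least $1/2$, none of these events occurs. In that case $X_B$ has length at least $N/3-m\ge N/4$, and Lemma 3 provides a list $w$ with
$$1-U_{h_{w,\theta}}(X_B)\le0.4+\frac{27n^2m}{2N^2}+\frac{9n^2m^2}{2N^2s}\le0.4+0.02+0.05<\tfrac12.$$
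Here $\theta=J/M$ is one of the allowed values. So $X_B$ is repairable with probability at least $1/2$.

If instead $B$ were uniform and independent of $X$, this probability would be at most $e^{-13\lambda}$, because $X\in E$. Part 3 of Lemma 2 and (3) yield
$$6I\ge6.5\lambda-\log2>6\lambda,$$
a contradiction. Hence $P^N(E)\le e^{-\lambda}$. ∎

## 6 Discussion

We have shown that goodness-of-fit rates established at a constant error level extend to every error level at a square-root cost in $\log(1/\beta)$, plus a parametric term. Equivalently, the error exponent grows at least quadratically in the sample size until it reaches order $N\epsilon^2$. For general composite nulls the exponent is divided by $\sqrt{\log d}$. These are bounds for all problems at once, and particular problems can have a milder dependence on $\beta$ [10].

Several questions remain. First, Theorem 5 shows that the factor $(\log d)^{1/4}$ in (7) is needed when $\lambda\approx\sqrt{\log d}$. We have not determined the exact dependence on $d$ for much larger $\lambda$. Second, the estimator of Theorem 2 is cheap to compute, but our tests evaluate a probability of size $\beta^{O(1)}$, and the test of Theorem 4 also searches over lists. We do not know whether $O(\lambda)$ calls to the original test could suffice. Finally, Theorem 2 requires the original estimator to be accurate on a small Kullback–Leibler neighborhood of $P$. A version that asks only for accuracy under bounded reweightings of $P$ would also cover models defined by moment conditions.

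## Appendix A. Technical Lemmas

### A.1 Proof of Lemma 2

**Construction.** Let $r_i$ be the density, with respect to $P_i$, of the conditional law of $X_i$ given $X_1,\ldots,X_{i-1}$. Put $H_i=\int(\sqrt{r_i}-1)^2\,dP_i$. The squared Hellinger distance is at most the Kullback–Leibler divergence, so the chain rule gives
$$\sum_i\mathbb EH_i\le I. \tag{10}$$
Define a retention probability $a_i$, a deficit measure $D_i$ and its mass $\Delta_i$ by
$$a_i=\min\Big\{1,\frac1{2r_i}\Big\},\qquad dD_i=\Big(\frac12-r_i\Big)_+dP_i,\qquad\Delta_i=D_i(\mathcal X).$$
Using independent auxiliary randomness for each $i$, set $B_i=1$ with probability $a_i(X_i)$. If $B_i=1$, put $X_i'=X_i$. Otherwise draw $X_i'$ from $(D_i+\frac12\delta_\perp)/(\Delta_i+\frac12)$. Obtain $X_i''$ from $X_i'$ by replacing $\perp$ with a fresh draw from $P_i$.

**Part 1.** Condition on all variables with index less than $i$. The conditional density of $X_i$ is still $r_i$. The event $B_i=1$ contributes the measure $\min\{r_i,\frac12\}\,dP_i$ to the law of $X_i'$, and has probability $\frac12-\Delta_i$. The event $B_i=0$ therefore contributes $D_i+\frac12\delta_\perp$. The sum is $\frac12P_i+\frac12\delta_\perp$, whatever the past. This proves part 1, and it also shows that $X''\sim\mathbf P$.

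**Part 2.** The conditional probability of an insertion at $i$ is $\Delta_i$. For every $r\ge0$,
$$(\sqrt r-1)^2-\big(\tfrac12-r\big)=2\big(\sqrt r-\tfrac12\big)^2\ge0.$$
Hence $\Delta_i\le H_i$, and (10) gives the claim.

**Part 3.** Given $X$, the $B_i$ are independent. The divergence of a coin with success probability $a$ from a fair coin is at most $(2a-1)^2$. For $a=\min\{1,1/(2r)\}$ we claim that
$$r(2a-1)^2\le6(\sqrt r-1)^2.$$
If $r\ge\frac12$, the left side equals $(\sqrt r-1)^2(1+r^{-1/2})^2$, and $(1+\sqrt2)^2<6$. If $r<\frac12$, it equals $r$, and $r<\frac12<6(1-2^{-1/2})^2$. Integrating against $P_i$ and using (10) proves part 3.

**Part 4.** Given $X$, the pairs $(B_i,X_i'')$ are independent. If $B_i=0$, then $X_i''$ has law $R_i=(D_i+\frac12P_i)/(\Delta_i+\frac12)$. The resampled sequence arises in the same way, with fair coins and with $P_i$ in place of $R_i$. Since $dD_i/dP_i\le\frac12$,
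$$\mathrm{KL}(R_i,P_i)\le\chi^2(R_i,P_i)=\frac{\mathrm{Var}_{P_i}(dD_i/dP_i)}{(\Delta_i+\frac12)^2}\le\frac{\Delta_i/2}{(\Delta_i+\frac12)^2}.$$
Given the past, $B_i=0$ has probability $\Delta_i+\frac12$. So coordinate $i$ adds at most $\mathbb E\Delta_i$ to the divergence in part 3. The total is at most $7I$, and discarding $B$ cannot increase it. ∎

### A.2 Proof of Lemma 3

The case $J=0$ is immediate. Otherwise call the $J$ deleted positions *marked*, and compare two ways of drawing $n$ positions of $z$.

- In scheme I the positions are drawn uniformly without replacement.
- In scheme II each draw is, with probability $\theta$, uniform over all marked positions. Otherwise it is uniform over the unmarked positions not yet drawn.

Couple the schemes step by step. Suppose that they agree before step $i$ and have drawn $\ell$ marked positions. At step $i$ both laws are uniform within each of three groups: used marked positions, unused marked positions and unused unmarked positions. The masses they give to the first group differ by $\ell/M$. The masses they give to the second differ by
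$$(J-\ell)\Big(\frac1{M-i+1}-\frac1M\Big)\le\frac{2J(i-1)}{M^2}.$$
The total variation distance at step $i$ is at most the sum of these two differences. Under scheme II, the number of marked draws before step $i$ has mean $(i-1)J/M$. Summing over $i$, the schemes disagree with probability at most $3n^2J/(2M^2)$.

Now let $w$ consist of the values at $s$ independent uniform marked positions. Modify scheme II so that each marked draw is a uniformly chosen entry of $w$. The modified scheme can be coupled to give the same values as scheme II unless some index of $w$ is chosen twice. This has probability at most $n^2\theta^2/(2s)$.

The rejection probability of $\phi$ is $U_\phi(z)$ under scheme I, and it is $\mathbb E_w[1-U_{h_{w,\theta}}(y)]$ under the modified scheme. So the claimed bound holds on average over $w$, and hence for some $w$. ∎

## Appendix B. Proof of Theorem 5

**Construction.** Let $\mathbb F$ be the field with $M$ elements. The categories are the *keys* $g\in\mathbb F$ and the *points* $y\in\mathbb F^2$. Fix a map $\psi:\mathbb F\to\{1,\ldots,n^2\}\times\{-1,1\}$ whose fibers all have the same size. The $g$-label of a point $y$ is $\psi(y_1+gy_2)$.

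For $\sigma\in\{-1,1\}^{n^2}$, let $S_{g,\sigma}$ be the set of points whose $g$-label $(i,b)$ satisfies $b=\sigma_i$. With $\nu=1/(2n)$, define
$$\mathcal C=\big\{P:\ P(\{g\})\ge\nu\text{ and }P(\{g\}\cup S_{g,\sigma})=1\text{ for some }g,\sigma\big\}.$$

**A test with error 0.1.** Draw $6n$ observations. Reject if none is a key, and otherwise let $g$ be the first key. Then draw a second sample. Reject if it contains a different key, or two points with $g$-labels $(i,1)$ and $(i,-1)$ for some $i$. Under the null only the first stage can reject, and it does so with probability at most $e^{-3}$.

Let $P$ be at distance at least $\epsilon\ge2\nu$ from $\mathcal C$, and fix $g$. Let $v$ be the mass of the other keys, and let $u_i$ be the smaller of the masses of the labels $(i,1)$ and $(i,-1)$. Moving these masses to $g$, and then at most $\nu$ more, produces a member of $\mathcal C$. Hence $v+\sum_iu_i\ge\epsilon/2$.

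Consider a batch whose size is Poisson with mean $4n/\epsilon$. If $v\ge\epsilon/4$, it contains a different key with probability at least $1-e^{-1}$. Otherwise the numbers $x_i=4nu_i/\epsilon$ sum to at least $n$. By Cauchy–Schwarz $\sum_ix_i^2\ge1$, and so $\sum_i\min\{x_i,1\}^2\ge1$. The batch then contains no conflicting pair with probability at most
$$\exp\Big(-\sum_i(1-e^{-x_i})^2\Big)\le e^{-1/4}.$$
Ten batches fail to reject with probability at most $e^{-2.5}<0.09$. Their total size exceeds $4000n/\epsilon$ with probability at most $0.01$. Thus $n_{0.1}(\epsilon)\le Cn/\epsilon$.

**Lower bound.** Let $Q$ be uniform on $\mathbb F^2$. It gives mass $1/2$ to each $S_{g,\sigma}$, so its distance from $\mathcal C$ is at least $1/2$. Let $Q_{g,\sigma}$ be uniform on $S_{g,\sigma}$, and write its density with respect to $Q$ as $1+f_{g,\sigma}$. Then $f_{g,\sigma}=\sigma_ib$ on points with $g$-label $(i,b)$.

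For $g\ne g'$, the variables $y_1+gy_2$ and $y_1+g'y_2$ are independent and uniform under $Q$. Hence
$$\mathbb E_Q[f_{g,\sigma}f_{g',\sigma'}]=\mathbb I\{g=g'\}\,\langle\sigma,\sigma'\rangle/n^2.$$
Let $W$ be the average of $Q_{g,\sigma}^N$ over uniform $g$ and $\sigma$. Then
$$\chi^2(W,Q^N)\le\frac1M\,\mathbb E\exp\Big(\frac{N\langle\sigma,\sigma'\rangle}{n^2}\Big)\le\frac1M\,e^{N^2/(2n^2)}.$$

Suppose that a test with $N$ observations has error $\beta$. If $N>n\sqrt{2\log M}$ we are done, because $d\le M^3$. Otherwise $\chi^2(W,Q^N)\le1$, so $\mathrm{TV}(W,Q^N)\le1/2$.

The distributions $\nu\delta_g+(1-\nu)Q_{g,\sigma}$ belong to $\mathcal C$. The average of their $N$-fold products dominates the measure $(1-\nu)^NW$. The two errors of the test therefore satisfy
$$2e^{-\lambda}\ge(1-\nu)^N\big(1-\mathrm{TV}(W,Q^N)\big)\ge\tfrac12e^{-N/n}.$$
This gives $N\ge n(\lambda-\log4)\ge n\lambda/2$. ∎

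## Appendix C. Adapting to an Unknown Lipschitz Constant

Here constants may depend on $k$ and $\alpha$. We use the following facts from [5, Lemma 2, Section 4.3.2 and Appendix F]. For $L\ge L_0$ and $\epsilon\le1/2$ there is a finite partition of $\mathbb R^k$ such that:

1. every $L$-Lipschitz density with $\|p-p_0\|_1\ge\epsilon$ is at binned $\ell_1$ distance at least $\epsilon/8$ from $p_0$;
2. the binned null can be tested against all multinomials at $\ell_1$ distance at least $\epsilon/8$, with error $0.1$, from $Cm(L,\epsilon)$ observations.

In addition $T_{1/2}(p_0)\ge cL_0^{-k/2}$, so that $m(L,\epsilon)\ge c(L/L_0)^{k/2}/\epsilon^2$.

*Proof of Corollary 2.* Suppose that $p$ is $L$-Lipschitz and $\|p-p_0\|_1\ge4\epsilon$. Applying fact 1 to $p_0+(p-p_0)/4$ shows that the binned $\ell_1$ distance of $p$ from $p_0$ is at least $\epsilon/2$. By fact 2 and Corollary 1 for binned total variation, these alternatives can be tested with error $e^{-\lambda}$ from $C(m(L,\epsilon)\sqrt\lambda+\lambda/\epsilon^2)$ observations.

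For $j\ge0$, put $L_j=2^jL_0$ and $\beta_j=\alpha/(2(j+1)^2)$. Then $\log(1/\beta_j)\le C\log(j+2)$. By the lower bound on $m$, error $\beta_j$ is attainable at $(L_j,\epsilon)$ whenever
$$N\ge Cm(L_j,\epsilon)\sqrt{\log(j+2)}.$$
For each $j$, run the test for the smallest $\epsilon\in\{2^{-1},2^{-2},\ldots\}$ that satisfies this condition, if there is one. Reject if any of these tests rejects. The level is at most $\sum_j\beta_j\le\alpha$.

Given $L$ and $\epsilon$ as in the corollary, choose $j$ with $L\le L_j<2L$ and a dyadic $\epsilon'\in(\epsilon/8,\epsilon/4]$. Since $m(L,\cdot)$ is decreasing, the condition holds at $(L_j,\epsilon')$. The $j$th test therefore has Type II error at most $\beta_j\le\alpha$. ∎

## Appendix D. Robustness and Privacy

*Proof of Corollary 3.* Use (8) to obtain a test with error $\beta=e^{-m-4}$ from $N\ge m$ observations. For $x\in\mathcal X^{3N}$, let $a(x)$ be the probability that this test rejects on a uniformly chosen subsample of size $N$. Put
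$$G_0=\{a\le20\beta\},\qquad G_1=\{1-a\le20\beta\}.$$
By Markov's inequality, $G_0$ has probability at least $0.95$ under each null, and $G_1$ has probability at least $0.95$ under each alternative.

Suppose that $x\in G_0$ and $x'\in G_1$ differ in at most $m$ positions. The subsample avoids these positions with probability at least
$$\prod_{i<m}\frac{2N-i}{3N-i}\ge2^{-m},$$
and on that event the test behaves identically on $x$ and $x'$. Thus $2^{-m}\le a(x)+1-a(x')\le40e^{-m-4}$, which is false.

Let $H(x)$ be the Hamming distance from $x$ to $G_0$. We have shown that $H=0$ on $G_0$ and $H>m$ on $G_1$. Changing one observation changes $H$ by at most one. Rejecting when $H>m/2$ therefore proves the first claim.

For the second claim, add Laplace noise of scale $m/5$ to $H$ before comparing it with $m/2$. The resulting test is $(5/m)$-differentially private, and its error is at most $0.05+\frac12e^{-2.5}<0.1$. ∎
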